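\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
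\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\la}{\lambda}
\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\Large\bf Category $\cO$, coherent sheaves, and the fixed scheme of a\\ symplectic resolution}
\bigskip

{\small
\begin{quote}
\noindent{\em Abstract.}
We show that category $\cO$ for a conical symplectic resolution can be described without quantizing. For every rational parameter, its derived category is equivalent to a category of equivariant complexes of coherent sheaves on the resolution, cut out by a condition on supports and by bounds on the weights at the fixed points. Standard modules correspond to categorical stable envelopes, and deforming the quantization parameter corresponds to deforming the variety. As a consequence, the coordinate ring of the torus-fixed scheme of the deformed cone maps canonically to the center of deformed category $\cO$. We prove that the part of the center which is common to all parameters has spectrum homeomorphic to this fixed scheme. This links Hikita's conjecture to category $\cO$ in all degrees, for every conical symplectic resolution with isolated fixed points. We also show that category $\cO$ is unchanged when the parameter is multiplied by an integer prime to its denominator, provided that the resolution is defined over $\Q$.
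\end{quote}}

\section{Introduction}

In 1990, Soergel showed that the center of a regular integral block of category $\cO$ for a semisimple Lie algebra is the coinvariant algebra of the Weyl group \cite{Soe}. This ring has two geometric descriptions:
\begin{itemize}
\setlength{\itemsep}{-1pt}
\item it is the cohomology ring of the Langlands dual flag variety;
\item it is the ring of functions on the scheme of fixed points of a maximal torus in the nilpotent cone.
\end{itemize}
The first description was taken up by Braden, Licata, Phan, Proudfoot, and Webster \cite{BLPPW}. They showed that the center of a deformed standard Koszul algebra has the formal structure of an equivariant cohomology ring, and they used this to derive a duality of Goresky and MacPherson \cite{GM} from Koszul duality. This was an early step in the theory of symplectic duality \cite{BLPW}, in which a conical symplectic resolution $X\to X_0$ has a category $\cO$, and the center of this category is expected to be the cohomology of a dual resolution $X^!$.

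The second description leads to Hikita's conjecture \cite{Hik}, which says that $H^*(X^!)$ is the coordinate ring of the fixed scheme of a torus acting on $X_0$. Its equivariant refinement, due to Nakajima (see \cite{KTWWY}), extends Goresky--MacPherson duality from degree two to all degrees. The conjecture has recently been established for quiver gauge theories \cite{OAI}, but it is false in general \cite{HKM}.

Taken together, the two predictions suggest that the center of category $\cO$ should be related to the fixed scheme, whether or not $X^!$ exists. The difficulty is that category $\cO$ consists of modules over a quantization of $X$, on which functions on $X_0$ do not act. Our aim in this paper is to remove this difficulty, by showing that category $\cO$ is also a category of complexes of coherent sheaves on $X$ itself.

Let $\bT=\C^\times$ act on $X$ in a Hamiltonian way with finitely many fixed points $p_\a$, indexed by a set $\cI$. Let $X^+$ be the attracting set, and let $\eta_\a$ be the sum of the positive tangent weights at $p_\a$. A class $s\in H^2_\bT(X;\Q)$ has a value $s_\a\in\Q$ at each fixed point. We define the {\bf window} $\cW_s$ to be the category of bounded equivariant complexes of coherent sheaves that are supported on $X^+$ and whose derived fiber at each $p_\a$ has its weights in
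$$\big[s_\a-\tfrac12\eta_\a,\; s_\a+\tfrac12\eta_\a\big].$$
On the quantum side, the geometric category $\cO_\la$ with parameter $\la\in H^2(X;\Q)$ is a direct sum of categories $\cO_s$, where $s$ runs over the equivariant lifts of $\la$ modulo $\Z$. Our first main result (Theorem \ref{main}) is the following.

\begin{theorem}\label{first}
There is an equivalence $D^b(\cO_s)\simeq\cW_s$ that takes standard modules to categorical stable envelopes. It extends to an equivalence between the formal deformation of $\cO_s$ obtained by varying $\la$ and the formal deformation of $\cW_s$ obtained from the universal Poisson deformation $\cX$ of $X$.
\end{theorem}

In particular, the algebra that governs deformed category $\cO$ is the completion of a graded algebra $\tilde A_\la$, the endomorphism algebra of a complex on $\cX$. Let $S$ be the ring of functions on the base of $\cX$. As in \cite{BLPPW}, the center $Z(\tilde A_\la)$ embeds in $\bigoplus_\a S$ through its action on deformed standard modules. Functions on the fixed scheme $\cX_0^\bT$ of the affinization $\cX_0$ also give elements of $\bigoplus_\a S$, by evaluation at the fixed points of $\cX$. Our second main result (Theorems \ref{hikita map} and \ref{homeo}) compares the two.

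\begin{theorem}\label{second}
For every rational $\la$, evaluation at the fixed points defines a graded homomorphism $\C[\cX_0^\bT]\to Z(\tilde A_\la)$ with nilpotent kernel. The induced map
$$\Spec\Big(\bigcap_\la Z(\tilde A_\la)\Big)\longrightarrow \cX_0^\bT$$
is finite and bijective.
\end{theorem}

Thus the categories $\cO$ determine the fixed scheme up to homeomorphism. Whenever the center is the equivariant cohomology of a dual variety, we obtain the homomorphism that Hikita and Nakajima conjectured to be an isomorphism (Corollary \ref{dual}).

The proof of Theorem \ref{first} also reveals a symmetry of the parameter space. If $X$ is defined over $\Q$ and $r$ is prime to the denominator of $\la$, then $\cO_\la\simeq\cO_{r\la}$ (Corollary \ref{galois}). Equivalences of this kind were studied for rational Cherednik algebras by Rouquier \cite{Rou}.

\begin{example}
Let $X=T^*\mathbb{P}^1$ with the standard action of $\bT$, so that $X^+$ is the union of the zero section and one cotangent fiber. Take $\la=0$ and $s=(\frac12,\frac12)$. Both intervals are equal to $[0,1]$. The window is generated by the structure sheaf of the fiber and by the line bundle of degree $-1$ on the zero section, suitably linearized. These correspond to the two simple modules in the principal block for $\mathfrak{sl}_2$. The deformed cone is the quadric $x^2+yy'=z^2$, and its fixed scheme is the pair of lines $x^2=z^2$. This is the spectrum of the center of the deformed block, and also of the equivariant cohomology ring of $\mathbb{P}^1$.
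\end{example}

The proof of Theorem \ref{first} is in the spirit of Deligne and Illusie \cite{DI}. Stable envelopes are rigid, so they can be quantized, and this exhibits $\cW_s$ as a degeneration of $D^b(\cO_s)$ (Sections \ref{sec:windows} and \ref{sec:deform}). To see that the degeneration is trivial we pass to characteristic $p$, where the quantization becomes a matrix algebra near the attracting set of the Frobenius twist of $X$ (Section \ref{sec:charp}). Pushing forward by Frobenius widens each interval from $\eta_\a$ to $(2p-1)\eta_\a$, and Morita equivalence narrows it to exactly $p\eta_\a$, which is the width of a window on the Frobenius twist (Section \ref{sec:main}). We study centers in Section \ref{sec:center}.

\begin{remark}
Several ingredients come from earlier work. Windows were developed by Halpern-Leistner \cite{HL}, and closed windows like ours appear in \cite{HLS}. Categorical stable envelopes are due to Halpern-Leistner, Maulik, and Okounkov. The idea that they correspond to Verma modules in large characteristic belongs to the program of Bezrukavnikov and Okounkov; see \cite{Ok}, and see \cite{SZZ} for the Springer resolution. The use of quantization in characteristic $p$ goes back to \cite{BMR,BK,Kal}, and our splitting argument is close to that of Kubrak and Travkin \cite{KT}.

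The closest published result that we know is due to Losev \cite{LoMod}. Under hypotheses on the reduction of the quantization, he identifies the reduction of category $\cO$ with a subquotient of a category of modular representations, and he deduces that category $\cO$ has a graded lift. Theorem \ref{first} needs no such hypotheses, identifies the resulting category in characteristic zero, and includes the deformation.

We do not claim that the grading is Koszul. The equivalence in Theorem \ref{first} depends on choices, but the homomorphism in Theorem \ref{second} does not.
\end{remark}

\section{Symplectic resolutions and their quantizations}\label{sec:prelim}

In this section we fix notation and state the results that we need from the literature. Let $X\to X_0=\Spec\C[X]$ be a {\bf conical symplectic resolution} of dimension $2n$, in the sense of \cite{BLPW}. Thus the map is a projective resolution, and $\bS=\C^\times$ acts on $X$ in such a way that $\C[X]$ is non-negatively graded, with only constants in degree zero, and the symplectic form has degree $d>0$. Let $\bT=\C^\times$ act in a Hamiltonian way, commuting with $\bS$, with finite fixed set $\{p_\a\mid\a\in\cI\}$. The word {\bf degree} will always refer to $\bS$, and the word {\bf weight} to $\bT$. We write $\sO$ for structure sheaves.

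Let $X_\a\cong\mathbb{A}^n$ be the attracting cell of $p_\a$, and let $X^+=\bigcup X_\a$. Our convention is that coordinates along $X_\a$ have negative weight. The cotangent weights at $p_\a$ are $\pm a_1,\dots,\pm a_n$ with $a_i>0$, and we put $\eta_\a=\sum a_i$. Using the weights of an ample line bundle, we order $\cI$ totally so that each $X_{\le\a}:=\bigcup_{\b\le\a}X_\b$ is closed.

We have $H^i(X,\sO)=0$ for $i>0$, and $\Pic X\cong H^2(X;\Z)$; see \cite{BPW,Nam}. Taking weights at the fixed points identifies $\Pic^\bT X=H^2_\bT(X;\Z)$ with a lattice $M\subset\Z^\cI$ that contains the constant vectors. Put $M':=M_\Q\cap\Z^\cI$. We choose linearizations of a basis of $\Pic X$. This gives coordinates $z$ on $\fp:=H^2(X;\C)$ and a linear section
$$c=(c_\a)\colon\fp\to M_\C.$$

Let $\cX\to\fp$ be the universal Poisson deformation \cite{Nam}, and let $S=\C[\fp]$, with $z$ in degree $d$. Both tori act on $\cX$, which is projective over $\cX_0=\Spec\C[\cX]$. The general fiber $X_z$ is affine. The fixed locus $\cX^\bT$ is a disjoint union of sections $z\mapsto p_\a(z)$.

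Let $\cD$ be the canonical quantization of $\cX$ over $\fp$, with parameter $\hbar$ of degree $d$. We use the following properties \cite{Lo12,BPW}. It is equivariant for both tori, and it has a global section $\mu$ of degree $d$ such that $[\mu,a]=\hbar\wt(a)\,a$ for homogeneous $a$. It has a graded anti-automorphism $\sigma$ that is the identity modulo $\hbar$ and sends $\hbar$ to $-\hbar$. Setting $z=\la\hbar$ gives the quantization $\cD_\la$ of $X$ with parameter $\la$, and a line bundle of class $\chi$ quantizes to a $\cD_{\la+\chi}$-$\cD_\la$-bimodule.

If $U$ is an invariant affine open set that meets $\cX^\bT$ only along the section $p_\a$, then the weight zero part of $\cD(U)$ modulo $\cD(U)_{<0}\cD(U)_{>0}$ is the algebra of scalars \cite[\S5]{Lo17}. Here the subscripts refer to weights. Let $h_\a$ be the image of $\mu$ in this quotient. It is a linear form in $z$ and $\hbar$.

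\begin{lemma}\label{hw}
After adding a linear form in $z$ and $\hbar$ to $\mu$, we have $h_\a=c_\a(z)-\frac12\eta_\a\hbar$ for all $\a$.
\end{lemma}

\begin{proof}
The form $h_\a$ is the eigenvalue of $\mu$ on a highest weight vector at $p_\a$. Tensoring with a quantized line bundle of class $\chi$ raises the weight of such a vector by $c_\a(\chi)$, and it changes the operator $\mu-\hbar\wt$ by a constant independent of $\a$. This determines the dependence on $z$.

We may normalize $\mu$ so that $\sigma(\mu)=\mu$. Then $\mu\equiv\sigma(h_\a)$ modulo $\cD_{>0}\cD_{<0}$. In the formal Weyl algebra at $p_\a$ we have
$$\mu=h_\a-\sum a_ix_iy_i=h_\a+\eta_\a\hbar-\sum a_iy_ix_i,$$
where $y_i$ has weight $a_i$ and $[y_i,x_i]=\hbar$. Hence $\sigma(h_\a)=h_\a+\eta_\a\hbar$, which determines the coefficient of $\hbar$.
\end{proof}

\begin{lemma}\label{hodge}
The following statements hold.
\begin{enumerate}
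\item $H^1(X,\Omega^1)$ vanishes in negative degrees, and the Chern classes of a basis of $\Pic X$ form a basis of its degree zero part.
\item The Kodaira--Spencer map of $\cX$ identifies $\fp$ with the degree $-d$ part of $H^1(X,T_X)$.
\item Nonzero homogeneous $\bT$-invariant sections of $\Omega^1$ and of $\Omega^1\otimes\Omega^1$ have positive degree.
\end{enumerate}
\end{lemma}

\begin{proof}
Stratify $X$ by the $\bS$-attracting sets of the components $F$ of $X^\bS$, which are projective. Write the conormal bundle of $F$ as $N_+\oplus N_-$ according to the sign of the degree, and let $r$ be the rank of $N_-$. The local cohomology of $\Omega^j$ along the stratum of $F$ is computed by a filtered complex whose associated graded is
$$R\Gamma\big(F,\;\Sym N_+\otimes\Sym N_-^*\otimes\det N_-^*\otimes\Omega^j|_F\big)[-r].$$
This lies in non-negative degrees, and its degree zero part is $R\Gamma(F,\Omega_F^{j-r})[-r]$. Since $\bT$ acts on $F$ with isolated fixed points, the Hodge numbers of $F$ vanish off the diagonal. So the degree zero part of $H^i(X,\Omega^j)$ vanishes for $i\ne j$. De Rham cohomology lies in degree zero, and (1) follows.

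The symplectic form gives an isomorphism $T_X\cong\Omega^1$ of degree $d$, so the two spaces in (2) have the same dimension. Suppose that the first order deformation in the direction $z$ is trivial. Then it is equivariantly trivial. The moment map has degree $d$, so its first order term is a constant. By Lemma \ref{hw} the vector $c(z)$ is constant, and hence $z=0$.

For (3), consider the cocharacter $t\mapsto(t^N,t)$ of $\bS\times\bT$ with $N\gg0$. Its open attracting cell is an affine space whose coordinates have positive weight for this cocharacter. The same is therefore true of all homogeneous sections of $\Omega^1$ and $\Omega^1\otimes\Omega^1$ on the cell.
\end{proof}

Let $\cU$ be the algebra spanned by the homogeneous global sections of $\cD$, and let $\cU_\la$ be its specialization at $\hbar=1$, $z=\la$. We write $\cO_\la$ for the geometric category $\cO$ of $\cD_\la$ \cite[\S3]{BLPW}. Up to equivalence, it depends only on $\la$ modulo $\Pic X$.

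\begin{theorem}[{\cite{BPW}, \cite[\S\S3, 5]{BLPW}}]\label{known}
After a large multiple of an ample class is added to $\la$, the following statements hold.
\begin{enumerate}
\item Taking sections is an equivalence from good $\cD_\la$-modules to finitely generated $\cU_\la$-modules. It identifies $\cO_\la$ with the modules on which the subalgebra of non-negative weight acts locally finitely.
\item The category $\cO_\la$ is highest weight with respect to the order on $\cI$. The simple object $L_\a$ is supported on $X_{\le\a}$ and has multiplicity one along $X_\a$.
\item The functor from $D^b(\cO_\la)$ to the derived category of $\cU_\la$-modules is fully faithful.
\end{enumerate}
\end{theorem}

We will always replace $\la$ by such a translate. If $s=c(\la)+t$ is a lift of $\la$, where $t$ is a constant, let $\cO_s\subset\cO_\la$ consist of the modules on which the generalized eigenvalues of $\mu+t$ are integers.

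Let $P$ be a minimal projective generator of $\cO_\la$, and let $A_\la=\End(P)$. Put $u=z-\la$. By (3), $P$ has no higher self-extensions over $\cU_\la$, so it has a unique flat lift $P_m$ to $\cU/\big((\hbar-1)+(u)^m\big)$ for every $m$. The algebra
$$\widehat A_\la:=\varprojlim\End(P_m)$$
is a flat deformation of $A_\la$ over $\C[[u]]$. Its module category is {\bf deformed category $\cO$}.

\section{Windows and stable envelopes}\label{sec:windows}

In this section we study the coherent side of Theorem \ref{first}. Except for the existence statement in Proposition \ref{exc}, the arguments work over any field, and we will also apply them to the fibers $X_z$ and to reductions of $X$ modulo $p$.

All complexes are bounded, coherent, and $\bT$-equivariant. We write $\Hom^\bullet$ for the weight zero part of $\RHom$. The weights of a complex at a fixed point are the weights of its derived fiber. Let $X^\a$ be the complement of the cells $X_\b$ with $\b<\a$, so that $X_\a$ is closed in $X^\a$. Let $K_\a\langle b\rangle$ be the structure sheaf of $X_\a$ with its generator placed in weight $b$. Its weights at $p_\a$ lie in $[b,b+\eta_\a]$.

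\begin{lemma}\label{local}
Let $F$ be a complex on $X^\a$, and let $b\in\R$.
\begin{enumerate}
\item If the weights of $F$ at $p_\a$ are at most $b+\eta_\a$, then the weights of the local cohomology $R\Gamma_{X_\a}(F)$ are at most $b$.
\item Suppose that $F$ is supported on $X_\a$ and that its weights at $p_\a$ lie in $[b,b+\eta_\a]$. If $b\notin\Z$, then $F=0$. If $b\in\Z$, then $F\cong V\otimes K_\a\langle b\rangle$, where $V=\Hom^\bullet(K_\a\langle b\rangle,F)$ is the weight $b$ part of $R\Gamma(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be the normal bundle of $X_\a$. The local cohomology has an exhaustive filtration with pieces $R\Gamma(X_\a,\Sym^jN\otimes\det N\otimes F|_{X_\a})[-n]$. Functions on $X_\a$ and sections of $N$ have non-positive weights, and $\det N$ has weight $-\eta_\a$ at $p_\a$. This proves (1).

In the situation of (2), the weights of $R\Gamma(F)$ are at most $b$ by (1). If $F\ne0$, then its top cohomology sheaf has a nonzero fiber at $p_\a$. The weights of this fiber occur both in $R\Gamma(F)$ and in the derived fiber of $F$, so they equal $b$. Thus $F=0$ whenever $b$ is not a weight of $R\Gamma(F)$.

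Now let $b\in\Z$. The ideal sheaf of $X_\a$ has positive weights at $p_\a$. Applying (1) to sheaf Hom from this ideal to $F$, we get $\Hom^\bullet(K_\a\langle b\rangle,F)=\Hom^\bullet(\sO\langle b\rangle,F)$. The cone of the evaluation map $V\otimes K_\a\langle b\rangle\to F$ satisfies the hypotheses of (2) and has no cohomology of weight $b$, so it vanishes.
\end{proof}

\begin{definition}
For $s\in M_\R$, put $b_\a=s_\a-\frac12\eta_\a$ and $\cI_s=\{\a\mid b_\a\in\Z\}$. The {\bf window} $\cW_s$ is the category of complexes supported on $X^+$ whose weights at each $p_\a$ lie in $[b_\a,b_\a+\eta_\a]$.

For $\a\in\cI_s$, an object of $\cW_s$ has {\bf leading term} $\a$ if it is supported on $X_{\le\a}$ and restricts to $K_\a\langle b_\a\rangle$ on $X^\a$. It is a {\bf stable envelope} of slope $s$ if, in addition, its weights at $p_\b$ are strictly greater than $b_\b$ for all $\b<\a$.
\end{definition}

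\begin{proposition}\label{exc}
A stable envelope $\Delta_\a=\Delta^s_\a$ with leading term $\a$ is unique up to isomorphism. On $X$ it exists and can be chosen $\bS$-equivariant. Whenever the stable envelopes exist for all $\a\in\cI_s$, they form a full exceptional collection in $\cW_s$, with $\Hom^\bullet(\Delta_\a,\Delta_\b)=0$ for $\b<\a$.

Moreover, any object with leading term $\a$ receives a map from $\Delta_\a$ whose cone is generated by the $\Delta_\b$ with $\b<\a$.
\end{proposition}

\begin{proof}
Let $F\in\cW_s$. For $\b<\a$, the sheaf Hom from $\Delta_\a$ to $F$ has weights less than $\eta_\b$ at $p_\b$. By Lemma \ref{local}(1) we may remove the cells $X_\b$ one at a time without changing the weight zero part of its cohomology. Hence
\begin{equation}\label{adj}
\Hom^\bullet(\Delta_\a,F)=\Hom^\bullet_{X^\a}(K_\a\langle b_\a\rangle,F).
\end{equation}
This gives uniqueness, exceptionality, and the stated vanishing.

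Suppose that $F$ is supported on $X_{\le\a}$. If $\a\notin\cI_s$, then $F$ vanishes on $X^\a$ by Lemma \ref{local}(2). If $\a\in\cI_s$, the same lemma and \eqref{adj} give a map $V\otimes\Delta_\a\to F$ whose cone vanishes on $X^\a$. Fullness and the last assertion follow by induction.

For existence we use \cite[Theorem 2.10]{HL}, applied to the group $\bS\times\bT$ and the strata $X_\b$ with $\b<\a$. It says that, given integers $w_\b$, every equivariant complex on $X^\a$ extends to a complex on $X$ with weights in $[w_\b,w_\b+\eta_\b)$ at each such $p_\b$. We take $w_\b=\lfloor b_\b\rfloor+1$.
\end{proof}

Tensoring with an equivariant line bundle of class $v\in M$ takes $\cW_s$ to $\cW_{s+v}$ and $\Delta_\a^s$ to $\Delta_\a^{s+v}$.

The next lemma will let us move the conditions above through a conical family. Let $B$ be an affine space with coordinates of positive degree and weight zero, and let $Y\to B$ be the pullback of $\cX$ along an equivariant map $B\to\fp$.

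\begin{lemma}\label{spec}
Let $F$ be an $\bS\times\bT$-equivariant perfect complex on $Y$ whose restriction $F_0$ to the central fiber is supported on $X_{\le\a}$. For each point $y\in B$, the following statements hold.
\begin{enumerate}
\item The restriction $F_y$ is supported on the cells of $Y_y$ indexed by $\b\le\a$.
\item The weights of $F_y$ at each fixed point are among those of $F_0$.
\item If $F_0|_{X^\a}$ is a sheaf, then so is $F_y|_{Y_y^\a}$, and their sections have the same character.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (2) is the graded Nakayama lemma, applied to each weight component of the restriction of $F$ to a fixed section.

For (1), let $Q$ be the coordinate ring of the image of the support of $F$ in the affinization of $Y$. Modulo the coordinates of $B$, its elements of positive weight are nilpotent, so its weights are bounded above. By Nakayama's lemma the weights of $Q$ are bounded above. Thus functions of positive weight vanish on the support, and every point of the support has a $\bT$-limit. If the support meets the cell of $Y_y$ indexed by $\b$, then, taking a $\bT$-limit followed by an $\bS$-limit, it contains $p_\b$. So $\b\le\a$.

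Finally, remove the cells with $\b<\a$ from all of the fibers. Each weight component of the sections of $F$ is then a perfect graded complex on $B$. Under the hypothesis of (3) its central fiber lies in cohomological degree zero, so it is a free module.
\end{proof}

We will also use the graded form of Grothendieck's existence theorem (see \cite{HLP}). Since $Y$ is projective over an affine cone, equivariant coherent sheaves and perfect complexes on $Y$ are equivalent to compatible systems of such objects on the infinitesimal neighborhoods of the central fiber.

\section{Deformed stable envelopes}\label{sec:deform}

In this section we construct a family of categories that contains both $\cW_s$ and $D^b(\cO_s)$. Fix $s\in M_\Q$ lifting $\la$, and fix $N>0$ with $Ns\in M$.

Choose a finitely generated subring $R\subset\C$, smooth over $\Z$, in which $2dN[M':M]$ is invertible. We take $R$ large enough that $\cX$, its symplectic form, the torus actions, the fixed sections and cells, a basis of $\Pic^\bT X$, and the complexes $\Delta_\a$ are defined over it. By generic freeness, we may assume that Lemma \ref{hodge}, the vanishing of $H^{>0}(X,\sO)$, and the defining properties of the $\Delta_\a$ hold on every geometric fiber. We will enlarge $R$ a finite number of further times.

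\begin{lemma}\label{spread}
We may choose $R$ so that $\cD$ and $\mu$ are defined over $R$, to all orders in $\hbar$.
\end{lemma}

\begin{proof}
For fixed $j$, the sheaf $\cD/\hbar^j$ is described by finitely many data on a finite invariant affine cover, so it is defined over some $R$. By the deformation theory of diagrams of algebras \cite{GS} and the Hochschild--Kostant--Rosenberg theorem, the obstruction to extending it by one more order lies in a group built from the degree $-jd$ parts of the modules $H^a(\cX,\Lambda^bT_{\cX/\fp})$ with $a+b=3$. The choices of extension are governed in the same way by $a+b=2$. These modules are finitely generated over a non-negatively graded ring, so the relevant parts vanish for $j\gg0$, over $\C$ and over $R$. Hence a sufficiently high truncation extends to all orders over $R$, and the extension becomes isomorphic to $\cD$ over $\C$.

The section $\mu$ lifts because $H^1(\cX,\sO)=0$. The derivation $\hbar^{-1}[\mu,-]-\wt$ vanishes to high order. If it were nonzero, its leading term would be a global vector field of very negative degree, and there are none.
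\end{proof}

Let $\Lambda=R[z,\hbar]$, let $\fm=(z,\hbar)$, and put $\cD_j=\cD/\fm^j\cD$. By a {\bf perfect complex over $\cD$} we mean a compatible system of $\bS\times\bT$-equivariant perfect complexes over the $\cD_j$. The obstruction to lifting a complex from $\cD_j$ to $\cD_{j+1}$ lies in $\Ext^2$ of its reduction, and lifts are classified by $\Ext^1$ \cite{Low}. In particular, exceptional objects lift uniquely.

\begin{lemma}\label{cartan}
Let $U$ be an invariant affine neighborhood of $p_\a$ containing no other fixed point. After enlarging $R$, we have
$$\cD_j(U)_0\big/\big(\cD_j(U)_{<0}\cD_j(U)_{>0}\big)_0=\Lambda/\fm^j$$
for all $j$, and $\mu$ maps to $h_\a$. The same holds after base change to any field.
\end{lemma}

\begin{proof}
The quotient is generated by $1$ over $\Lambda$, since this is true for $j=1$. The sheaf $K_\a\langle0\rangle$ is exceptional on $U$, so it lifts to a module that is flat over $\Lambda/\fm^j$. The quotient acts on the highest weight space of this module, which is free of rank one. This proves the first claim. Since $\mu$ has degree $d$, its image is determined by the case $j=2$, which follows from Lemma \ref{hw}.
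\end{proof}

Let $\tilde\Delta_\a$ be the lift of $\Delta_\a$ to a perfect complex over $\cD$. Define a dg category $\bE$ with object set $\cI_s$ by taking the derived limit of the complexes $\Hom^\bullet_{\cD_j}(\tilde\Delta_\a,\tilde\Delta_\b)$, one degree at a time. The reductions of these complexes modulo $\fm$ are perfect over $R$, so each $\bE(\a,\b)$ is a perfect complex of graded $\Lambda$-modules, and its formation commutes with base change. We have $\bE(\a,\a)\simeq\Lambda$, and $\bE(\a,\b)\simeq0$ for $\b<\a$.

\begin{definition}
The {\bf classical} and {\bf quantum specializations} of $\bE$ are
$$\bE^{\mathrm{cl}}:=\bE|_{\hbar=0}\qquad\text{and}\qquad\bE^{\mathrm{q}}:=\bE|_{\hbar=1}.$$
We regard the first as linear over $R[z]$ and the second as linear over $R[u]$, where $u=z-\la$.
\end{definition}

By the existence theorem, $\bE^{\mathrm{cl}}$ is the category formed by the lifts of the stable envelopes to $\cX$. The other specialization is described by the following result.

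\begin{proposition}\label{quantum}
For every $m$, taking sections gives a fully faithful functor from $\bE^{\mathrm q}\otimes\C[u]/(u)^m$ to the derived category of $\cU/\big((\hbar-1)+(u)^m\big)$-modules. For $m=1$, it takes $\a$ to the standard object of $\cO_s$ indexed by $\a$.
\end{proposition}

\begin{proof}
First let $m=1$. Restricting $\tilde\Delta_\a$ to $z=\la\hbar$ and inverting $\hbar$ gives a complex with good cohomology. Let $N_\a$ be its complex of sections. By Theorem \ref{known}(1), every good module has a resolution by free modules, and these have no higher cohomology. It follows that the specialization of $\bE(\a,\b)$ is the weight zero part of $\RHom_{\cU_\la}(N_\a,N_\b)$.

The weight spaces of $R\Gamma(X,\Delta_\a)$ are finite-dimensional and its weights are bounded above. By Nakayama's lemma the same holds for $N_\a$, so the cohomology of $N_\a$ lies in $\cO_\la$. Write $s=c(\la)+t$. The operator $\mu+t\hbar-\hbar\wt$ is a natural endomorphism of equivariant $\cD$-modules, so it acts on $\tilde\Delta_\a$ by an element of $\Lambda$. Evaluating on the generator near $p_\a$, we find that this element is $c_\a(z-\la\hbar)$. Thus the weight grading of the cohomology of $N_\a$ is the grading by eigenvalues of $\mu+t$. Therefore this cohomology lies in $\cO_s$, and $\RHom(N_\a,N_\b)$ is concentrated in weight zero. This proves full faithfulness for $m=1$, and the general case follows by filtering by powers of $(u)$.

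As $s$ runs over the lifts of $\la$ modulo $\Z$, the sets $\cI_s$ partition $\cI$, so we obtain one object $N_\a\in D^b(\cO_\la)$ for each $\a\in\cI$. It is supported on $X_{\le\a}$, and on $X^\a$ it is a single module of multiplicity one. By Theorem \ref{known}(2), it agrees with $L_\a$ modulo the subcategory generated by the $L_\b$ with $\b<\a$. By induction this subcategory is generated by the $N_\b$ with $\b<\a$, and $\RHom(N_\a,N_\b)=0$ for all such $\b$. These two properties characterize the standard object.
\end{proof}

\section{Quantizations in positive characteristic}\label{sec:charp}

Throughout this section, $k$ is an algebraic closure of the residue field of a closed point of $\Spec R$, and $p$ is its characteristic. We base change everything to $k$ without changing the notation. Let $X'$ and $\cX'$ be the Frobenius twists of $X$ and $\cX$. The tori act on them through Frobenius, so that all degrees and weights are multiplied by $p$. We call a degree or weight {\bf reduced} when it has been divided by $p$.

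Let $Y\to\Spec\Lambda$ be the pullback of $\cX'$ along the map given in our coordinates by
$$(z,\hbar)\longmapsto z^p-\hbar^{p-1}z.$$

\begin{proposition}\label{azumaya}
There is an equivariant locally free sheaf of algebras $\cA$ of rank $p^{2n}$ on $Y$ such that $\cA/\fm^j\cA\cong\cD_j$, compatibly for all $j$. It is an Azumaya algebra where $\hbar\ne0$.
\end{proposition}

\begin{proof}
We proceed in three steps.

\medskip
{\em Step 1: the Poisson center lifts.} The Poisson center $\sO'$ of $\sO_\cX$ is generated by $k[z]$ and the $p$th powers. Suppose that every local section $f$ of $\sO'$ has a lift $\tilde f$ to $\cD$ with $[\tilde f,-]\equiv0$ modulo $\hbar^m$. This holds for $m=2$. The reduction of $\hbar^{-m}[\tilde f,-]$ modulo $\hbar$ is a Poisson vector field, and hence corresponds to a closed relative one-form $\theta_f$.

We claim that $\theta_f$ is independent of the lift, up to exact forms. Two lifts differ by an element $\hbar^ig$ with $i\ge1$. If $i\le m-2$, then $g$ is Poisson central modulo $\hbar$. Subtracting from $g$ a lift of the kind that we have assumed to exist increases $i$ and does not affect $\theta_f$. If $i\ge m-1$, then $\theta_f$ changes by an exact form. This proves the claim.

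By the Cartier isomorphism, $f\mapsto[\theta_f]$ is a derivation from $\sO'$ to its sheaf of relative differentials, that is, an endomorphism of that sheaf. It has weight zero and degree $-(m-1)d$. If it is nonzero, its leading term in $z$ gives a nonzero invariant endomorphism of $\Omega^1_{X'}$ whose degree is a negative multiple of $d$. Since $p\nmid d$, its reduced degree is at most $-d$. The symplectic form turns it into an invariant section of $\Omega^1\otimes\Omega^1$ of reduced degree at most zero, contradicting Lemma \ref{hodge}(3).

So $\theta_f$ is exact on affine open sets, and we can correct $\tilde f$ by a multiple of $\hbar^{m-1}$ to replace $m$ by $m+1$. In the limit we find that the center $\cZ$ of $\cD$ is a flat deformation of $\sO'$. The sheaf $\cD$ is locally free of rank $p^{2n}$ over $\cZ$, since this holds modulo $\hbar$.

\medskip
{\em Step 2: the center.} The sheaves $\cZ/\fm^j\cZ$ form an equivariant deformation of $X'$ over $\Lambda$. Two such deformations that agree below order $j$ differ at order $j$ by an element of $H^1(X',T_{X'})\otimes\fm^j/\fm^{j+1}$ of degree zero. The first factor must have reduced degree $-jd/p$, so by Lemma \ref{hodge}(1) this group vanishes unless $j=p$. By Lemma \ref{hodge}(2), our deformation is the pullback of $\cX'$ along a map $\kappa$ whose coordinates are homogeneous polynomials of order $p$ in $z$ and $\hbar$.

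To find $\kappa$, compare two functions on this pullback. The first is the central element $\mu^p-\hbar^{p-1}\mu$. By Lemma \ref{cartan}, its value on the fixed section $\a$ is
$$h_\a^p-\hbar^{p-1}h_\a=c_\a(z^p-\hbar^{p-1}z).$$
The second is the pullback of the moment map of $\cX'$, whose value is $c_\a(\kappa)$. Both have degree $pd$, and they agree modulo $\fm$. Since all degrees in $k[X']$ are multiples of $p$, their difference lies in $\Lambda$. As $p\nmid[M':M]$, the map $c$ remains injective modulo constant vectors over $k$. Hence $\kappa=z^p-\hbar^{p-1}z$. The existence theorem now produces $\cA$.

\medskip
{\em Step 3: the Azumaya property.} We follow \cite[Proposition 3.8]{BK}. Let $y\in Y$ be a closed point at which $\hbar\ne0$. Its $\bS$-orbit extends to a map $\Spec k[t]\to Y$. The pullback of $\cA$ is a free $k[t]$-algebra $Q$ such that $Q/tQ$ is the ring of functions on the Frobenius neighborhood of a point of $X$, and $\hbar^{-1}[-,-]$ induces the Poisson bracket on $Q/tQ$. This Poisson algebra has no proper nonzero Poisson ideals, and its Poisson center is $k$. Intersecting an ideal or the center of $Q\otimes k(t)$ with $Q$ and reducing modulo $t$, we see that $Q\otimes k(t)$ is central simple. By equivariance it is isomorphic to $\cA_y\otimes k(t)$.
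\end{proof}

The coordinates of $\la$ lie in $\F_p$, so the restriction of $Y$ to the line $z=\la\hbar$ is $X'\times\mathbb{A}^1$. Likewise, for $m\le p$, the restriction $Y_m$ of $Y$ to $\{\hbar=1,\ (u)^m=0\}$ is the $m$th order neighborhood of $X'$ in $\cX'$, with base coordinates $-u$.

Let $\widehat Y_m$ be the base change of $Y_m$ to the completion of $k[Y_m]^\bT$ at the vertex, and put $\widehat X=\widehat Y_1$. The group $\bT$ acts on these schemes. The map $\widehat Y_m\to Y_m$ is flat and is an isomorphism over every infinitesimal neighborhood of the attracting set. So it does not change the category of complexes supported there.

\begin{proposition}\label{split}
There is a $\bT$-equivariant vector bundle $E$ on $\widehat Y_m$ with an equivariant isomorphism $\cA\cong\mathcal{E}nd(E)$.
\end{proposition}

\begin{proof}
First let $m=1$. The scheme $\widehat X$ is regular and connected. The Brauer class of $\cA$ is invariant under $\bT(k)$ and has order a power of $p$. To show that it vanishes, it is enough to show that every invariant $p$-torsion class vanishes.

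On the \'etale site of a regular scheme of characteristic $p$ there is an exact sequence
$$0\to\Gm/p\xrightarrow{\ d\log\ }\Omega^1\xrightarrow{\ C^{-1}-1\ }\Omega^1/d\sO\to0,$$
where $C^{-1}$ is the inverse Cartier operator \cite{Shi}. The $p$-torsion in $H^2(\Gm)$ is the quotient of $H^1(\Gm/p)$ by the classes of line bundles.

The coherent cohomology of $\widehat X$ is obtained from that of $X'$ by completing each weight space with respect to degree. The sheaf $d\sO\cong\sO/\sO^p$ has no higher cohomology. Thus $C^{-1}$ is a $p$-linear operator on $H^1(\Omega^1)$, and it multiplies degrees by $p$. By Lemma \ref{hodge}(1), its fixed vectors lie in degree zero and are the $\F_p$-linear combinations of Chern classes. Therefore every $p$-torsion Brauer class is the image of a global one-form $\theta$.

If the class is invariant, we may average $\theta$ over a large finite subgroup of $\bT(k)$ of order prime to $p$, and so assume that $\theta$ has weight zero. By Lemma \ref{hodge}(3), $\theta$ is then a series of terms of positive degree. Put $\theta_0=\theta$, and lift $C^{-1}\theta_i$, degree by degree, to a form $\theta_{i+1}$. The sum $\sum\theta_i$ converges, and $(C^{-1}-1)\sum\theta_i=-\theta$. So the class vanishes, and $\cA\cong\mathcal{E}nd(E)$.

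The group $\bT$ acts on the Severi--Brauer scheme $\mathbb{P}(E)$ of $\cA$. Every line bundle on a regular connected scheme with an action of $\Gm$ can be linearized. Linearizing the tautological bundle makes $E$ equivariant. Finally, the obstructions to lifting an equivariant splitting from $\widehat Y_m$ to $\widehat Y_{m+1}$ lie in copies of $H^2(\widehat X,\sO)=0$.
\end{proof}

\section{Category $\cO$ and coherent sheaves}\label{sec:main}

In this section we prove Theorem \ref{first}. We keep the notation of Section \ref{sec:charp}, and we begin by locating the weights of the splitting bundle $E$.

\begin{lemma}\label{weights of E}
After enlarging $R$ and twisting $E$ by a character, there is a vector $v\in M$ with the following properties.
\begin{enumerate}
\item The highest and lowest weights of $E$ at $p_\a$ are $v_\a\pm\frac12(p-1)\eta_\a$, and each has multiplicity one.
\item The vector $s':=(s-v)/p$ satisfies $Ns'\in M$ and $\cI_{s'}=\cI_s$.
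\end{enumerate}
\end{lemma}

\begin{proof}
Restrict $\cA$ to the line $\{p_\a\}\times\mathbb{A}^1$ over $z=\la\hbar$. Its character is constant along this line. At $\hbar=0$ it is the character of a truncated polynomial ring on generators of weights $\pm a_i$. So the character $e_\a$ of the fiber of $E$ satisfies
$$e_\a(t)\,e_\a(t^{-1})=\prod_{i=1}^n\frac{1-t^{pa_i}}{1-t^{a_i}}\cdot\frac{1-t^{-pa_i}}{1-t^{-a_i}}.$$
It follows that $e_\a$ is a monomial times a product of cyclotomic polynomials other than $t-1$. Hence it is symmetric about some number $v_\a$, and it satisfies (1). Since $p$ is odd, $v_\a\in\Z$. By symmetry, the weight of $\det E$ at $p_\a$ is $p^nv_\a$.

Let $X_c$ be the fiber of $X\to X_0$ over the vertex. It is projective and connected, and it contains the fixed points. Over $\C$ we have $H^2_\bT(X_c;\Z)=M$. By proper base change and constructibility, we may choose $R$ so that, on every geometric fiber, the image of $H^2_\bT(X_c;\Z_\ell(1))$ in $\Z_\ell^\cI$ is $M\otimes\Z_\ell$ for each of the finitely many primes $\ell$ dividing $2[M':M]$. An integer vector that lies in all of these images lies in $M$. So the weights of any equivariant line bundle on $X_c$ form a vector in $M$. After a twist by a character, the Frobenius kernel of $\bT$ acts trivially on $\det E$, and we may apply this to its reduced weights. Thus $p^nv\in M$, and therefore $v\in M$.

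The Lie algebra of $\bT$ acts trivially on $X'$, so its generator $\wt$ acts linearly on $E$. The operator $\mu-\wt$ commutes with $\cA$. It is therefore a function on $\widehat X$, and it takes the same value at all of the fixed points. By Lemma \ref{cartan}, applied to the finite graded $k[\hbar]$-algebra $\cA|_{\{p_\a\}\times\mathbb{A}^1}$, the element $\mu$ acts on the highest weight vector of the fiber of $E$ by $c_\a(\la)-\frac12\eta_\a$. The weight of this vector is congruent to $v_\a-\frac12\eta_\a$. Hence $s_\a-v_\a$ is independent of $\a$ modulo $p$. After twisting $E$ by a character, it is zero modulo $p$.

The vector $N(s-v)\in M$ is now divisible by $p$ in $\Z^\cI$, and hence in $M$. Finally,
$$p\big(s'_\a-\tfrac12\eta_\a\big)\equiv s_\a-\tfrac12\eta_\a\pmod\Z,$$
and all denominators are prime to $p$, so $\cI_{s'}=\cI_s$.
\end{proof}

The existence theorem lets us regard $\tilde\Delta_\a$ as a perfect complex of $\cA$-modules on $Y$. By Lemma \ref{spec}, its restriction $F_\a$ to $Y_m$ is supported on $X'_{\le\a}$. By Proposition \ref{split}, we have $F_\a\cong E\otimes G_\a$ for an equivariant perfect complex $G_\a$ on $Y_m$ with the same support, and
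\begin{equation}\label{morita}
\Hom^\bullet(G_\a,G_\b)\simeq\bE^{\mathrm q}(\a,\b)\otimes k[u]/(u)^m,
\end{equation}
compatibly with composition. The following proposition is the main step in the proof.

\begin{proposition}\label{transfer}
The weights of $G_\a$ are divisible by $p$. With respect to reduced weights, the restriction of $G_\a$ to $X'$ is the stable envelope of slope $s'$ with leading term $\a$.
\end{proposition}

\begin{proof}
We may take $m=1$. Consider the derived fiber of $\tilde\Delta_\a$ at the point $p_\b$ of the central fiber $X'$ of $Y$. It is the derived restriction of $\Delta_\a$ to the Frobenius neighborhood of $p_\b$ in $X$. Functions on this neighborhood have weights of absolute value at most $(p-1)\eta_\b$. By Lemma \ref{spec}(2), the weights of $F_\a$ at $p_\b$ lie in
$$\big[s_\b-\tfrac12\eta_\b-(p-1)\eta_\b,\;\; s_\b+\tfrac12\eta_\b+(p-1)\eta_\b\big],$$
with the lower endpoint excluded if $\b<\a$.

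The extreme weights of a tensor product are the sums of the extreme weights of its factors. Subtracting those of $E$, given by Lemma \ref{weights of E}, we find that the weights of $G_\a$ at $p_\b$ lie in
$$\big[s_\b-v_\b-\tfrac12p\eta_\b,\;\; s_\b-v_\b+\tfrac12p\eta_\b\big]=p\cdot\big[s'_\b-\tfrac12\eta_\b,\;\; s'_\b+\tfrac12\eta_\b\big],$$
again with the lower endpoint excluded if $\b<\a$.

By Lemma \ref{local}(2), the restriction of $G_\a$ to $X'^\a$ has the form $V\otimes K_\a$, with generator of weight $p(s'_\a-\frac12\eta_\a)\in p\Z$. By Lemma \ref{spec}(3), the restriction of $F_\a$ is a sheaf whose highest weight space is one-dimensional. Hence $V=k$.

Finally, $G_\a$ is exceptional by \eqref{morita}, and so it is indecomposable. The Frobenius kernel of $\bT$ acts trivially on $X'$, so it acts on $G_\a$ by a single character. We have just seen that this character is trivial.
\end{proof}

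We now return to characteristic zero. Call a dg category over a ring {\bf directed} if it has a finite ordered set of objects, its morphism complexes are perfect, each endomorphism complex is the ground ring, and the morphisms that decrease the order vanish.

\begin{lemma}\label{return}
Let $\bE_1$ and $\bE_2$ be directed dg categories over $R[u]$ with the same objects. Suppose that, for a dense set of closed points of $\Spec R$, they become equivalent over $k[u]/(u)^m$ by an equivalence that fixes the objects. Then they become equivalent in the same way over $\C[u]/(u)^m$. If this holds for every $m$, the equivalences can be chosen compatibly.
\end{lemma}

\begin{proof}
After localizing $R$, the cohomology groups of all morphism complexes at $u=0$ are free. By homotopy transfer, we may replace the completions of the two categories with strictly unital $A_\infty$ categories over $R[[u]]$ whose morphism spaces are free of finite rank and whose differentials vanish at $u=0$. An equivalence between such categories is an $A_\infty$ isomorphism. By directedness it has only finitely many components.

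Thus the isomorphisms modulo $(u)^m$ form a scheme of finite type over $R$. Its image in $\Spec R$ is constructible and dense, so it contains the generic point. This proves the first claim. The set of isomorphisms over $\C$ is a torsor under an algebraic group of automorphisms. The images of these groups at any fixed level form a descending chain of closed subgroups, which stabilizes. So the inverse limit of the torsors is nonempty.
\end{proof}

\begin{theorem}\label{main}
For every $s\in M_\Q$, there is an equivalence $D^b(\cO_s)\simeq\cW_s$ that takes the standard objects to the stable envelopes. The image of a minimal projective generator lifts to an $\bS\times\bT$-equivariant complex $\cP_s$ on $\cX$. The graded algebra
$$\tilde A_\la:=\bigoplus_s\End(\cP_s)^\bT,$$
where $s$ runs over the lifts of $\la$ modulo $\Z$, is free of finite rank over $S$. Its completion at $z=0$ is isomorphic to $\widehat A_\la$, by an isomorphism that takes $z$ to $u$ and respects the deformed standard modules.
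\end{theorem}

\begin{proof}
Fix $m$. The closed points of $\Spec R$ with residue field $\F_p$, where $p\ge m$ and $p\equiv1\pmod N$, are dense. Indeed, any nonempty open subset has a point over a number field containing the $N$th roots of unity, and infinitely many primes split completely in that field.

At such a closed point we have $\cX'=\cX$. Lemma \ref{weights of E} gives $s'\equiv ps'\equiv s$ modulo $M$. By Proposition \ref{transfer}, after tensoring with one equivariant line bundle, the complexes $G_\a$ are lifts of the stable envelopes $\Delta^s_\a$. These lifts are unique. So \eqref{morita} identifies $\bE^{\mathrm q}$ with $\bE^{\mathrm{cl}}$ over $k[u]/(u)^m$, with $z=-u$. We remove the sign by acting with an element of $\bS$. By Lemma \ref{return}, there are compatible equivalences over $\C[u]/(u)^m$ for all $m$.

For $m=1$, Propositions \ref{exc} and \ref{quantum} give $D^b(\cO_s)\simeq\cW_s$. The indecomposable projectives of a highest weight category are obtained from the standard objects by iterated universal extensions. Their images in $\cW_s$ are therefore $\bS$-equivariant. Their sum has no nonzero self-extensions outside of cohomological degree zero, so it lifts to a perfect graded module over $\bE^{\mathrm{cl}}$, and hence to a complex $\cP_s$ on $\cX$. By Nakayama's lemma, $\Hom^\bullet(\cP_s,\cP_s)$ is a free $S$-module, and $\cP_s$ generates the same thick subcategory as the lifted stable envelopes.

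Under the equivalences above and Proposition \ref{quantum}, the restriction of $\bigoplus_s\cP_s$ to order $m$ goes to a flat lift of $P$. This lift must be $P_m$, which proves the last assertion.
\end{proof}

So far we have used only the primes congruent to $1$. The other primes give the following result.

\begin{corollary}\label{galois}
Suppose that $X$, the action of $\bT$, the fixed points, and the line bundles on $X$ are defined over $\Q$. If $r$ is prime to the order of $\la$ in $H^2(X;\Q)/H^2(X;\Z)$, then $\cO_\la$ and $\cO_{r\la}$ are equivalent as highest weight categories.
\end{corollary}

\begin{proof}
Choose $N$ so that $Ns\in M$ for all lifts $s$ of $\la$ with $\cI_s\ne\emptyset$. After changing $r$ by a multiple of the order of $\la$, we may assume that it is prime to $N$. The closed points of $\Spec R$ whose characteristic satisfies $rp\equiv1\pmod N$ are dense. At these points $X'\cong X$, by the rationality hypothesis, and $s'\equiv rs$ modulo $M$.

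Proposition \ref{transfer} and Lemma \ref{return}, with $m=1$, give $D^b(\cO_s)\simeq\cW_{rs}$. Theorem \ref{main} gives $\cW_{rs}\simeq D^b(\cO_{rs})$. The composite preserves standard objects, and hence projective objects.
\end{proof}

\section{Centers and fixed schemes}\label{sec:center}

In this section we work over $\C$ and prove Theorem \ref{second}. We now write $\tilde\Delta_\a$ for the lift of $\Delta_\a$ to $\cX$. The deformed standard modules over $\tilde A_\la$ are $\tilde V_\a=\Hom^\bullet(\cP_s,\tilde\Delta_\a)$.

Recall that $\C[\cX_0^\bT]$ is the quotient of $\C[\cX]$ by the ideal generated by the functions of nonzero weight. Evaluation along the fixed sections gives a homomorphism
$$\operatorname{ev}\colon\C[\cX_0^\bT]\longrightarrow\bigoplus_{\a\in\cI}S.$$
Every fixed point of $\cX_0$ is the image of a fixed point of $\cX$, because the fibers are projective. So the kernel of $\operatorname{ev}$ is the nilradical.

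\begin{theorem}\label{hikita map}
The center of $\tilde A_\la$ acts on each $\tilde V_\a$ by a character. These characters embed $Z(\tilde A_\la)$ in $\bigoplus_\a S$ as a graded subalgebra that contains the image of $\operatorname{ev}$. Thus there are canonical homomorphisms
$$\C[\cX_0^\bT]\to Z(\tilde A_\la)\qquad\text{and}\qquad\C[X_0^\bT]\to Z(A_\la).$$
\end{theorem}

\begin{proof}
A function $f\in\C[\cX]^\bT$ acts by multiplication on all equivariant complexes on $\cX$, so it defines a central element of $\tilde A_\la$. It acts on $\tilde\Delta_\a$ by an element of $\End(\tilde\Delta_\a)^\bT=S$. Looking at the highest weight vector near $p_\a$, we see that this element is $f(p_\a(z))$.

For general $z$ the variety $X_z$ is affine, so invariant functions separate its fixed points. Hence $\Hom^\bullet(\tilde\Delta_\a,\tilde\Delta_\b)$ has torsion cohomology when $\a\ne\b$. It follows that over the fraction field of $S$, the algebra $\tilde A_\la$ is the product of the endomorphism algebras of the $\tilde V_\a$. Since $\tilde A_\la$ is free over $S$, a central element is determined by its characters. In particular, the element defined by $f$ depends only on the image of $f$ in $\C[\cX_0^\bT]$. This gives the first homomorphism, and setting $z=0$ gives the second.

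Both are independent of the choices in Theorem \ref{main}, since the image of $f$ in $\widehat A_\la$ is the unique central element with characters $f(p_\a(u))$.
\end{proof}

In the terminology of \cite{BLPPW}, Theorem \ref{hikita map} says in particular that $Z(\tilde A_\la)$ is a strong localization algebra. Symplectic duality predicts that, for suitable $\la$, it is the equivariant cohomology ring of the dual resolution.

\begin{corollary}\label{dual}
Suppose that for some rational $\la$, the localization algebra $Z(\tilde A_\la)$ is isomorphic to $H^*_{T^!}(X^!)$, where $X^!$ is a conical symplectic resolution with a torus $T^!$. Then there is a unique $S$-algebra homomorphism $\C[\cX_0^\bT]\to H^*_{T^!}(X^!)$ that is compatible with restriction to the fixed points. It has nilpotent kernel, it is an isomorphism over the generic point of $\fp$, and it specializes to a homomorphism $\C[X_0^\bT]\to H^*(X^!)$.
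\end{corollary}

\begin{proof}
Existence, uniqueness, and the statement about the kernel follow from Theorem \ref{hikita map}. Generically $\cX\to\cX_0$ is an isomorphism, so both rings become the ring of functions on the fixed sections.
\end{proof}

For a single $\la$ the center can be much larger than the fixed scheme; for example, $\cO_\la$ may be semisimple. To recover the fixed scheme we use all of the parameters at once. Put
$$Z:=\bigcap_{\la\in H^2(X;\Q)}Z(\tilde A_\la)\subset\bigoplus_{\a\in\cI}S.$$

\begin{theorem}\label{homeo}
The map $\Spec Z\to\cX_0^\bT$ is finite and bijective.
\end{theorem}

\begin{proof}
The ring $Z$ lies between the image of $\operatorname{ev}$ and $\bigoplus_\a S$. So the map is finite and surjective, and every closed point of $\Spec Z$ is the image of a pair $(\a,z)$. Fix $z\in\fp$, and let $J\subset\cI$ be the set of $\a$ for which $(\a,z)$ maps to a given point of $\Spec Z$. Let $J^c$ be its complement. We must show that $p_\a(z)$ and $p_\b(z)$ have different images in $\cX_0$ whenever $\a\in J$ and $\b\in J^c$.

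For the rest of the proof we work on $X_z$. By Lemmas \ref{spec} and \ref{local}(2), the restrictions of the complexes $\tilde\Delta_\a^s$ are the stable envelopes on $X_z$, and we denote them by $\Delta^s_\a$. Let $\cW_{s,J}$ be the subcategory generated by those with $\a\in J\cap\cI_s$. If $\a\in J$ and $\b\in J^c$, then some element of $Z$ acts by different scalars on the specializations of $\tilde V_\a$ and $\tilde V_\b$ at $z$. Hence there is an orthogonal decomposition
\begin{equation}\label{decomp}
\cW_s=\cW_{s,J}\oplus\cW_{s,J^c}.
\end{equation}
This holds for real $s$ as well, since every real slope has the same window and stable envelopes as some rational slope.

For $\la\in H^2(X;\R)$, let $\cC_J^\la$ be the triangulated category generated by the $\cW_{s,J}$ for all real lifts $s$ of $\la$. By Lemma \ref{local}(1), there are no morphisms from $\cW_{s+t}$ to $\cW_s$ when $t$ is a positive constant. So the windows for the various lifts are semiorthogonal. Together with \eqref{decomp}, this shows that $\cC_J^\la$ is closed under direct summands and that
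$$\cC_J^\la\cap\cC_{J^c}^\la=0.$$

We claim that $\cC_J^\la$ does not depend on $\la$. Let $\la'$ be close to $\la$. Given a lift $s$ of $\la$ and $\a\in J\cap\cI_s$, let $s(\a)$ be the lift of $\la'$ that agrees with $s$ at $p_\a$. The objects $\Delta_\a^{s(\a)}$ obtained in this way are exactly the generators of $\cC_J^{\la'}$. A small shift of a closed interval does not add any integers to it, so $\Delta_\a^{s(\a)}$ lies in $\cW_s$. It is indecomposable and has leading term $\a$, so it lies in $\cW_{s,J}$. By the last part of Proposition \ref{exc} and induction on $\a$, these objects generate $\cW_{s,J}$. Only finitely many lifts $s$ modulo $\Z$ have nonzero windows, so one neighborhood of $\la$ works for all of them. Thus $\cC_J^\la$ is locally constant in $\la$, which proves the claim. We now drop the superscript.

It follows that $\cC_J$ is closed under tensoring with characters and with powers of an ample line bundle. Every equivariant perfect complex on $X_z$ is a summand of a bounded complex of sums of such line bundles. So $\cC_J$ is closed under tensoring with all complexes, and the same is true of $\cC_{J^c}$. For $\a\in J$ and $\b\in J^c$, the tensor product of stable envelopes $\Delta_\a\otimes\Delta_\b$ lies in both categories, and therefore vanishes. Hence the two factors have disjoint supports.

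Choose one stable envelope for each element of $\cI$. Their supports cover $X_z^+$. Thus $X_z^+$ is a disjoint union of two closed sets, one containing the fixed points indexed by $J$ and the other containing the rest. The fiber of $\cX\to\cX_0$ through any $p_\a(z)$ is connected and lies in $X_z^+$, so it meets only one of these sets.
\end{proof}

\section{Example: Hilbert schemes}

We end with an example in which the part of the center above the degree of the moment map is essential. Let $X$ be the Hilbert scheme of $\ell$ points in $\C^2$ with center of mass at the origin. The fixed points are indexed by partitions of $\ell$, the space $\fp$ is one-dimensional, and the general fiber of $\cX$ is a Calogero--Moser space of pairs of traceless matrices $(x,y)$. At the fixed point indexed by a partition, the eigenvalues of $xy$ are $z$ times the contents of its boxes, up to a common shift and rescaling \cite{Wil}.

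The moment map $\operatorname{tr}(xy)$ records only the sum of the contents, and this is the information seen by Goresky--MacPherson duality. It does not distinguish the partitions $(3,3)$ and $(4,1,1)$. Applying Theorem \ref{hikita map} to the functions $\operatorname{tr}\big((xy)^j\big)$ shows that, for every rational parameter and every $j$, the center of deformed category $\cO$ contains an element whose characters are $z^j$ times the $j$th power sums of the contents. These elements separate all partitions.

In this example such elements are familiar from the Jucys--Murphy elements of the Hecke algebra, and Corollary \ref{galois} recovers the fact that category $\cO$ for the Cherednik algebra of the symmetric group, at a large positive rational parameter, depends only on the denominator (compare \cite{Rou}). The usual explanation of both facts goes through the Knizhnik--Zamolodchikov functor. Theorems \ref{first} and \ref{second} give the corresponding statements for conical symplectic resolutions where no such functor is known.

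\end{document}
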